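\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\VV}{\mathbb V}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\ws}[1]{\langle #1\rangle}

\title{Ax--Schanuel for Shimura varieties with polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the degree of the weakly special subvariety in the Ax--Schanuel theorem. The bound is polynomial in the degree of the algebraic variety for compact Shimura varieties and for ball quotients, and polynomial in its degree and height for every Shimura variety.
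\end{abstract}

\maketitle

\centerline{CONTENTS}
\begin{itemize}
\item[1.] Introduction
\end{itemize}
\centerline{I. Monodromy invariants on a curve}
\begin{itemize}
\item[2.] Preliminaries
\item[3.] Some growth estimates
\item[4.] Proof of Theorem 1.4, and ball quotients
\end{itemize}
\centerline{II. Ax--Schanuel with polynomial bounds}
\begin{itemize}
\item[5.] Proof of Theorem 1.3
\item[6.] Proof of Theorem 1.1 and Corollary 1.2
\item[7.] Derivatives and variations of Hodge structure
\end{itemize}

\section{Introduction}

Let $X=\Gamma\backslash\Omega$ be a connected pure Shimura variety with adjoint group $G$. Write $q:\Omega\to X$ for its uniformization and $D\subset\Omega\times X$ for the graph of $q$. Fix projective embeddings over $\Qb$ of the compact dual $\widehat\Omega$ and of the Baily--Borel compactification $X^*$, the latter by a power of the canonical bundle. An \emph{algebraic subvariety} $W\subset\Omega\times X$ is an analytic irreducible component of $\widehat W\cap(\Omega\times X)$, where $\widehat W\subset\widehat\Omega\times X$ is closed, irreducible and algebraic. Its \emph{degree} is that of the projective closure of $\widehat W$. If this closure is defined over $\Qb$, the \emph{height} of $W$ is the absolute logarithmic height of its Chow form.

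Let $U$ be an irreducible component of $W\cap D$. The Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{MPT} says that if $\dim W<\dim U+\dim X$, then $U$ projects into a proper weakly special subvariety. Our main result says how complicated that subvariety can be.

\begin{thm}\label{main}
There are constants $c,\kappa$, depending only on $X$ and the embeddings, with the following property. Let $W\subset\Omega\times X$ be an algebraic subvariety of degree $d$, and let $U$ be an irreducible component of $W\cap D$. Then the projection of $U$ to $X$ lies in a weakly special subvariety $Z$ such that
\[
\dim Z\le\dim W-\dim U
\]
and
\begin{enumerate}
\item[(a)] $\deg Z\le c\,d^{\kappa}$, if $X$ is compact or $\Omega$ is a ball;
\item[(b)] $\deg Z\le c\,(d+h)^{\kappa}$, for any $X$, if $W$ is defined over $\Qb$ and has height $h$;
\item[(c)] $\deg Z\le\exp(c\,d^{\kappa})$, for any $X$ and $W$.
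\end{enumerate}
\end{thm}

The bound in (b) does not involve the field of definition of $W$. Polynomial growth is the best one can ask for. Indeed, if $\widetilde Z\subset\Omega$ lifts a weakly special subvariety $Z$, then $W=\widetilde Z\times Z$ has degree $O(\deg Z)$, and $Z$ is the only possible choice for the graph over $\widetilde Z$. Thus $\kappa\ge1$ already for the square of a Shimura curve. We do not determine the best exponent. We expect (a) to hold for all $X$, but we have not proved this; for $\mathcal A_g$, for instance, we obtain only (b) and (c).

One can also treat all $W$ of a given degree at once.

\begin{cor}\label{uniform}
Suppose that $X$ is compact and $G$ is $\Q$-simple. For each $d$ there is a finite union $E_d$ of proper special subvarieties, of total degree at most $c\,d^\kappa$, with the following property. If $\deg W\le d$ and $U$ is a positive-dimensional component of $W\cap D$ with $\dim W<\dim U+\dim X$, then $U$ projects into $E_d$.
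\end{cor}

The theorem of \cite{MPT} has been extended to pure and mixed variations of Hodge structure \cite{BT,Ch,GK} and to principal connections \cite{BCFN}; see \cite{Pi} for a survey. Daw--Ren \cite{DR} deduced from it that the weakly optimal subvarieties of a given variety come from finitely many families of weakly special subvarieties. Pila--Scanlon \cite{PS} and Binyamini--Daw \cite{BD} bound the degrees of the atypical loci \emph{inside} a given variety, and \cite{BD,BU} give algorithms which find the families. Urbanik \cite{Ur} bounds the degrees of Hodge loci in terms of the norms of the tensors defining them. What we need is a bound for those norms, and to our knowledge the estimates of Theorem \ref{main} are new. (A recent preprint on effective Zilber--Pink is cited in \cite{GZP}. We have not seen it and do not use it.)

Write $\ws Y$ for the smallest weakly special subvariety containing an irreducible set $Y$. Theorem \ref{main} rests on the following geometric counterpart of the endomorphism estimates of Masser--W\"ustholz \cite{MW}.

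\begin{thm}\label{closure}
Let $Y\subset X$ be an irreducible closed subvariety of degree $d$, and of height $h$ in case \textup{(b)}. For very general $y\in Y$, every weakly special subvariety $Z$ with $y\in Z\subset\ws Y$ satisfies the bounds \textup{(a)--(c)}. In particular $\ws Y$ does.
\end{thm}

This in turn comes from a statement about curves. For a smooth complex algebraic curve $C$ with $\chi(C)<0$, let $C_0$ be the compact surface obtained by removing the open cusp neighbourhoods bounded by horocycles of hyperbolic length $1$. Given a polarized variation of $\Z$-Hodge structure $\VV$ on $C$, call a point \emph{$T$-moderate} if the successive minima of the lattice there, for the Hodge norm, lie in $[1/T,T]$.

\begin{thm}\label{fixed}
Suppose that $\VV$ has neat monodromy, that $T\ge\max(2,|\chi(C)|)$, and that every point of $C_0$ is $T$-moderate. Then at some point of $C_0$ the monodromy invariants are spanned by lattice vectors of Hodge norm at most $T^\kappa$, where $\kappa$ depends only on the Hodge numbers.
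\end{thm}

Estimating generators of the monodromy group, as in Deligne's finiteness theorem \cite{De}, gives only an exponential bound. Instead we continue a tuple of flat sections for as long as its norm stays polynomially bounded, however far that takes us. Either we meet a small new relation, or the tuple remains single-valued. In the second case it is invariant, since otherwise its growth would need more area than $C$ has.

The growth estimate is in the spirit of Hwang--To \cite{HT}. It uses a negative power of the norm, as do the height functions of Eskin--Margulis--Mozes \cite{EMM}. The passage from tensors to volumes follows ideas of Einsiedler--Margulis--Venkatesh \cite[\S17]{EMV}, and the use of multiplicity estimates in \S6 follows \cite{Bi,BD}. The dimension inequality in Theorem \ref{main} is obtained from \cite{MPT}.

\bigskip
\centerline{I. Monodromy invariants on a curve}

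\section{Preliminaries}

\subsection{Conventions}
Passing to a fixed finite cover changes degrees and heights at most linearly, so we assume that $\Gamma\subset G(\R)^+$ is neat. Implied constants depend only on $X$; in \S3 and \S4.1 they depend only on the Hodge numbers. Parameters such as $d$ and $T$ are taken to be at least $2$, so that $T^{O(1)}$ absorbs constant factors.

A lattice whose successive minima lie in $[1/T,T]$ has a basis in which its norm agrees with the sup norm up to a factor $T^{O(1)}$. By Cramer's rule, the linear relations among boundedly many lattice vectors of norm at most $T$ are therefore spanned by integer relations of size $T^{O(1)}$.

\subsection{Weakly special subvarieties}\label{wsp}
The \emph{monodromy group} $M$ of an irreducible subvariety $Y\subset X$ is the Zariski closure in $G$ of the image of $\pi_1(Y^{\rm sm})$. It is connected, by neatness. We use the following facts.

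The group $M$ is semisimple without compact $\Q$-factors, and is normal in the generic Mumford--Tate group of $Y$ \cite{An}. One has $\ws Y=q(M(\R)^+z)$ for $z$ in the corresponding lift of $Y$ \cite{Mo}. Consequently, if a weakly special $Z\subset\ws Y$ contains a point which is Hodge generic in $Y$, its monodromy group is a normal $\Q$-subgroup of $M$.

The degree of a subvariety of $X$ is proportional to its volume for the invariant K\"ahler metric \cite{Mu}.

The bundle $\cP=\Gamma\backslash(\Omega\times G(\C))$, its foliation by the sets $\Omega\times\{g\}$, and the maps
\[
\pi(z,g)=q(z)\in X,\qquad \beta(z,g)=g^{-1}z\in\widehat\Omega
\]
are algebraic and defined over a number field $k_0$ \cite[Chapter III]{Mi}. The group ${\rm Aut}(\C/k_0)$ permutes the weakly special subvarieties. Indeed, these are the irreducible subvarieties which are maximal for the dimension of their monodromy group \cite{KO}, and that group is the differential Galois group of the restriction of $\cP$.

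Fix a rational representation $V\supset\g$ of $G$ such that every connected semisimple subgroup $M\subset G_\C$ is the pointwise stabilizer of $V_\C^M$. This is possible because $G_\C/M$ is affine and there are finitely many conjugacy classes of such $M$. Fix $\Gamma$-stable lattices $V_\Z$ and $\g_\Z$, with $\g_\Z$ a Lie ring, and a base point $o\in\Omega$. Then $V$ defines a polarized variation $\VV$ on $X$. Its Hodge norm $\|\cdot\|_z$ changes by a factor $e^{O(t)}$ when $z$ moves a distance $t$.

\subsection{Degrees and heights}\label{elim}
We use the geometric and arithmetic B\'ezout theorems \cite{BGS} in the following form. In a projective space of fixed dimension, taking components, intersections, singular or critical loci, and images, starting from varieties and maps of degree at most $d$ and height at most $h$, produces varieties of degree $d^{O(1)}$ and height $(d+h)^{O(1)}$.

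If $Y\subset X$ is a curve of degree $d$, then $|\chi(Y^{\rm sm})|\le d^{O(1)}$. By the Milnor--Thom bound, $Y^{\rm sm}$ meets any fixed semialgebraic set in $d^{O(1)}$ connected components.

\section{Some growth estimates}

Let $\VV$ be a polarized variation of rank $r\ge2$ on $C$, with neat monodromy. Give $C$ its hyperbolic metric, of area $2\pi|\chi(C)|$. For a nonzero local flat section $v$ of $\VV_\R^s$, where $s\le r$, put $u=\log\|v\|$. By the Schwarz lemma for period maps \cite{Sc}, the period map is uniformly Lipschitz. Hence $|du|\le c_0$ for a constant $c_0\ge1$.

\begin{lemma}\label{super}
There is $\delta=\delta(r)>0$ such that $\Delta u\ge\delta|du|^2$. Equivalently, $\|v\|^{-\delta}$ is superharmonic.
\end{lemma}

\begin{proof}
Work in a local coordinate $\zeta$, write $\theta\,d\zeta$ for the Higgs field, and normalize $\|v\|=1$ at the point considered. The Hodge metric is a harmonic map to the space of positive definite forms. Its two partial derivatives are given by the self-adjoint operators $\theta+\theta^*$ and $i(\theta-\theta^*)$. The first two derivatives of $\|e^{tA}v\|^2$ at $t=0$, for $A$ self-adjoint, are $2\langle Av,v\rangle$ and $4\|Av\|^2$. It follows that
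\[
|du|^2=4|\langle\theta v,v\rangle|^2,\qquad
\Delta u=4\big(\|\theta v\|^2+\|\theta^*v\|^2\big)-2|du|^2 .
\]
Let $v^p$ be the Hodge components of $v$, and $n_p=\|v^p\|$. Then
\[
|\langle\theta v^p,v^{p-1}\rangle|^2\le n_pn_{p-1}\|\theta v^p\|\,\|\theta^*v^{p-1}\|.
\]
At most $r$ of the $n_p$ are nonzero and $\sum n_p^2=1$, so $\sum n_pn_{p-1}\le\rho:=\cos\frac{\pi}{r+1}$. By Cauchy--Schwarz,
\[
|\langle\theta v,v\rangle|^2\le\tfrac{\rho}{2}\big(\|\theta v\|^2+\|\theta^*v\|^2\big).
\]
So we may take $\delta=2(\rho^{-1}-1)$.
\end{proof}

A \emph{$b$-region} is an open set $O\subset C$, together with a single-valued, nowhere zero flat section $v$ on it, such that $u<b$ on $O$ and $u\to b$ at every boundary point of $O$ in $C$. Note that a path starting in $O$ stays in $O$ as long as the continuation of $u$ along it stays below $b$.

\begin{lemma}\label{energy}
For a $b$-region $O$ and $a\le b-2$,
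\[
\int_{O\cap\{u<a\}}|du|^2\ll|\chi(C)|\,e^{-\delta(b-a)/2}.
\]
\end{lemma}

\begin{proof}
Let $\varphi(t)$ be the continuous function equal to $1$ for $t\le a$, equal to $e^{-\delta(t-a)/4}$ on $[a,b-2]$, linear on $[b-2,b-1]$, and zero afterwards. Put $f=\varphi(u)$ on $O$ and $f=0$ elsewhere. This is a bounded Lipschitz function supported in $O$. Since $C$ is complete of finite area and $du$ is bounded, we may integrate by parts:
\[
\delta\int f^2|du|^2\le\int f^2\Delta u=-2\int f\langle df,du\rangle .
\]
By Cauchy--Schwarz,
\[
\int_O\varphi(u)^2|du|^2\le4\delta^{-2}\int_O\varphi'(u)^2|du|^2 .
\]
On $[a,b-2]$ we have $4\delta^{-2}\varphi'^2=\varphi^2/4$, so that part of the right side is absorbed by the left. The rest is $O(|\chi(C)|e^{-\delta(b-a)/2})$.
\end{proof}

We now pass from small energy to small oscillation. The curve may have arbitrarily short closed geodesics, so its thin parts need a separate argument.

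\begin{prop}\label{values}
There is a constant $\kappa_0$ with the following property. Let $T\ge\max(2,|\chi(C)|)$ and let $O$ be a $b$-region. Then the values below $b-\kappa_0\log T$ which $u$ takes at $T$-moderate points of $O$ form a set of measure at most $1/2$.
\end{prop}

\begin{proof}
Put $a=b-\kappa_0\log T$ and $\eta=\epsilon T^{-4}$, where $\epsilon>0$ is a small constant.

\emph{The thick part.} The points of injectivity radius at least $\eta$ are covered by $O(T\eta^{-2})$ embedded discs of radius $\eta/2$. A disc meeting $O\cap\{u<a\}$ lies in $O\cap\{u<a+c_0\}$. Let $w$ be the oscillation of $u$ on it. As $u$ is Lipschitz, it differs from its mean by at least $w/4$ on a subset of area $\gg w^2$. The Poincar\'e inequality and Lemma \ref{energy} give
\[
w^4\ll\int_{\rm disc}|du|^2\ll T^{1-\delta\kappa_0/2}.
\]
If $\kappa_0$ is large, these oscillations sum to at most $1/4$.

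\emph{The thin part.} The remaining points form at most $3T$ annuli, around cusps or short geodesics. Consider one which contains a $T$-moderate point. We claim that its monodromy $\gamma$ is trivial.

At that point $\gamma$ has operator norm at most $e^{2c_0\eta}$. Its eigenvalues are algebraic integers of degree at most $r$, so for small $\epsilon$ they are roots of unity. By neatness $\gamma$ is unipotent. Putting it in triangular form in an orthonormal basis, we find for the Hilbert--Schmidt norm
\[
\|\gamma-1\|_{\rm HS}^2=\|\gamma\|_{\rm HS}^2-r\ll\eta .
\]
Thus $\gamma$ moves each lattice vector of norm at most $T$ by less than $1/T$, and so fixes it. These vectors span, which proves the claim.

The covering of $C$ associated with the annulus is a cylinder $(\R/\Z)\times I$. Its metric is $\lambda(t)$ times the flat one, where $\lambda(t)=1/t$ or $\ell/\cos(\ell t)$. In both cases $1/\lambda$ is $1$-Lipschitz, and the annulus lifts into $\{\lambda\le3\eta\}$. By the claim, the period map $\Phi$ is single-valued on the cylinder. Let $\mu(t)\ll\lambda(t)$ be the maximum of $|d\Phi|$, for the flat metric, on the circle at height $t$.

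Fix a large constant $L$, and then a small constant $\lambda_0$. A subcylinder of length $2L$ in $\{\lambda\le\lambda_0\}$ maps into a translate of a fixed small coordinate ball of the period domain. In these coordinates $\Phi'$ is holomorphic and periodic, with zero constant Fourier coefficient. On the middle circle it is therefore $O(e^{-2\pi L})$ times its maximum, and so
\[
\mu(t)\le\tfrac12\max_{|t'-t|\le L}\mu(t').
\]
Iterating, $\mu$ decays exponentially with the distance from the boundary of $\{\lambda\le\lambda_0\}$. On our annulus this distance is $\gg1/\eta$. Since $|du|\ll|d\Phi|$, the oscillation of $u$ on the annulus is less than $1/(12T)$ when $\epsilon$ is small. In particular, an annulus of this kind which meets $O\cap\{u<a\}$ lies in $O$. Together these annuli contribute at most $1/4$.
\end{proof}

\section{Proof of Theorem 1.4, and ball quotients}

\subsection{Proof of Theorem \ref{fixed}}
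Rank one is trivial, so let $r\ge2$. Let $F$ be the space of monodromy invariants. Call a tuple $v=(v_1,\dots,v_s)$ of linearly independent lattice vectors at a point $y\in C_0$ \emph{admissible} if its span contains $F$. There is an admissible tuple with $s=r$ and norm $T^{O(1)}$, and an invariant admissible tuple spans $F$. So it suffices to apply the following claim at most $r$ times.

\smallskip
\noindent\emph{Claim. If $v$ is admissible and not invariant, and $B\ge\max(T,\|v\|)$, then at some point of $C_0$ there is an admissible tuple with fewer members and of norm $B^{O(1)}$.}
\smallskip

Put $b=A\log B$, with $A$ a large constant. Continue $v$ to the universal cover. In the preimage of $C_0$, let $R$ be the component of $\{u<b\}$ containing our lift of $y$.

Suppose that two points of $R$ over the same point of $C_0$ give different tuples $v',v''$ there. An invariant vector has the same coordinates with respect to $v'$ and $v''$. Hence $F$ lies in
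\begin{equation}\label{kernel}
\Big\{\sum a_iv_i' : \sum a_i(v_i'-v_i'')=0\Big\}.
\end{equation}
This space has dimension less than $s$. By \S2.1 it is spanned by lattice vectors of norm $B^{O(1)}$, as required.

Otherwise $v$ descends to the image $R'\subset C_0$ of $R$. We show that this is impossible. A boundary horocycle containing a point of $R'$ with $u\le b-2c_0$ has length $1$, so it lies in $R'$. Then $v$ extends over the cusp neighbourhood which it bounds. Add all such neighbourhoods to $R'$. In the resulting set, $\{u<b-2c_0\}$ is a $(b-2c_0)$-region.

As $v$ is not invariant, $R'\ne C_0$. So $u$ takes every value in $[\log B,b)$ on the connected set $R'$, all of whose points are $T$-moderate. For large $A$ this contradicts Proposition \ref{values}. \qed

\subsection{Ball quotients}
For these, no hypothesis is needed on how far the curve enters the cusps.

\begin{prop}\label{ball}
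Let $X$ be a noncompact ball quotient, $Y\subset X$ an irreducible curve of degree $d$, and $C=Y^{\rm sm}$. The invariants of $\VV|_C$ are spanned by lattice vectors of Hodge norm $d^{O(1)}$, at a point of a fixed compact set $X_0\subset X$.
\end{prop}

\begin{proof}
Choose disjoint horoball neighbourhoods of the cusps. Their fundamental groups are unipotent, by neatness. Define a second norm $|\cdot|$ on $\VV$ as follows. Outside the horoballs it is the Hodge norm. Inside, it is the Hodge norm at the nearest point of the bounding horosphere. The successive minima for $|\cdot|$ are bounded above and below. In a horoball,
\begin{equation}\label{weights}
\|v\|^2=\sum_j\tau^j|v_{(j)}|^2 .
\end{equation}
Here $\log\tau\ge0$ is proportional to the distance to the horosphere, and $v=\sum v_{(j)}$ is the orthogonal splitting of the weight filtration of the cusp. This filtration is rational and flat. The norms induced by $|\cdot|$ on its graded pieces are constant, because the horosphere is an orbit of the unipotent radical.

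Choose small semialgebraic neighbourhoods of the cusps inside the horoballs, with compact complement $X_0$. Cover them by finitely many simply connected semialgebraic open sets which lift into Siegel sets, for example sectors in a toroidal compactification. Call the components of $C\setminus X_0$ \emph{deep components}. Each has a boundary point in $X_0$, since a small neighbourhood of a point of $X^*$ contains no projective curve.

By \S\ref{elim} there are $d^{O(1)}$ deep components. Any two points of one of them are joined in it by $d^{O(1)}$ arcs, each lying in one set of the cover. A word of length $m$ in fixed elements of a unipotent group has norm $m^{O(1)}$. So transport along such a path changes $|\cdot|$ by a factor $d^{O(1)}$.

We now prove the Claim of \S4.1, for base points $y\in C\cap X_0$ and $B\ge\max(d,\|v\|)$. Put $b=A\log B$, and let $R$ be the component of $\{|v|<e^{2b}\}$ through $y$ in the universal cover of $C$. If $v$ does not descend to the image $R'$ of $R$, we use \eqref{kernel} with the norm $|\cdot|$, and carry the new tuple to $X_0$ along a path as above.

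Suppose then that $v$ descends. For $\log B<a\le b$, let $O_a$ be the component of $R'\cap\{u<a\}$ containing $y$. The two norms are comparable over $X_0$, so the paths above give $|v|\le d^{O(1)}e^a$ on $O_a$. Hence for large $A$ the closure of $O_b$ lies in $R'$, and $O_b$ is a $b$-region.

Now take $a=\log B+1$. Since $v$ is not invariant, $u$ takes all values in $[a-1,a)$ on $O_a$. Let $T=B^{A'}$, where $A'$ is large but independent of $A$. At a point of $O_a$ which is not $T$-moderate, $\tau$ exceeds a fixed positive power of $T$. The highest nonzero component $v_{(j)}$ represents a nonzero lattice vector in a graded piece, so $|v_{(j)}|\gg1$. By \eqref{weights} and $u<a$, this forces $j\le0$. Therefore
\[
\|v\|^2=|v_{(0)}|^2+O(|v|^2/\tau),
\]
and $|v_{(0)}|$ is constant on the deep component. For large $A'$, the values in $[a-1,a)$ taken at such points thus have measure less than $1/4$. The remaining values are taken at $T$-moderate points. For large $A$ this contradicts Proposition \ref{values}.
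\end{proof}

\bigskip
\centerline{II. Ax--Schanuel with polynomial bounds}

\section{Proof of Theorem 1.3}

Say that a connected $\Q$-subgroup of $G$ has \emph{size at most $T$} if its Lie algebra is spanned by vectors of $\g_\Z$ of norm at most $T$ at $o$.

\subsection{From size to degree}

\begin{lemma}\label{volume}
Let $M\subset G$ be a connected semisimple $\Q$-subgroup of size at most $T$, and let $N$ be a connected normal $\Q$-subgroup of $M$. Then $N$ has size $T^{O(1)}$. Every weakly special subvariety with monodromy group $N$ has degree $T^{O(1)}$.
\end{lemma}

\begin{proof}
The semisimple subalgebras of $\g_\R$ fall into finitely many $G(\R)^+$-conjugacy classes. Each class has a representative $\m_0$ stable under the Cartan involution at $o$.

Let $w$ be the wedge product of a basis of $\m$ consisting of lattice vectors of norm at most $T$. Let $Q$ be the form on $\bigwedge^\bullet\g$ induced by the Killing form. Then $Q(w,w)$ is a nonzero integer, so $w/|Q(w,w)|^{1/2}$ has norm $T^{O(1)}$. Up to sign, this vector lies on the orbit of the corresponding vector $w_0$ for $\m_0$, and that orbit is closed. The least $t$ such that every point of the orbit of norm at most $s$ is $gw_0$ with $\|g\|\le t$ is a finite semialgebraic function of $s$. It therefore grows polynomially. Hence $\m_\R={\rm Ad}(g)\m_0$ with $\|g\|\le T^{O(1)}$.

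It follows that the projection $p$ of $\m$ onto its ideal $\mathfrak n$ has norm $T^{O(1)}$. For $x,y\in\m\cap\g_\Z$, the Killing form of $\m$ takes the integer value ${\rm tr}({\rm ad}\,x\,{\rm ad}\,y\,|\,\mathfrak n)$ at $(px,y)$. So the denominator of $p$ divides the discriminant of that form, which is $T^{O(1)}$. This bounds the size of $N$. By linear algebra, $N$ is then the stabilizer of a tuple $v$ of vectors in $V_\Z$ of norm $T^{O(1)}$.

Put $z_0=go$, $\Omega_N=N(\R)^+z_0$ and $\Gamma_N=\Gamma\cap N(\R)^+$. The Cartan involution at $z_0$ preserves $\mathfrak n$. So $\Omega_N$ is totally geodesic, and is equivariantly isometric to the lift of any weakly special subvariety with group $N$. It suffices to bound the volume of $\Gamma_N\backslash\Omega_N$.

We first show that at least half of this volume maps to within distance $O(\log T)$ of $q(o)$. By Moore's theorem, some unipotent one-parameter subgroup acts ergodically on $\Gamma_N\backslash N(\R)^+$. Choose an equidistributed orbit starting near the identity. Along it, the lattice $\g_\Z$ with its Hodge norm follows a unipotent trajectory. At the start every sublattice has covolume at least $\rho=T^{-O(1)}$. By Kleinbock--Margulis \cite[Theorems 5.2, 5.3]{KM}, the proportion of time for which there is a nonzero vector shorter than $\epsilon\rho$ is $O(\epsilon^\alpha)$, with $\alpha>0$ depending only on $\dim G$. By reduction theory, a point with no such vector is within $O(\log(1/\epsilon\rho))$ of $\Gamma o$. A small constant $\epsilon$ gives the assertion.

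Thus, for a ball $\mathcal B$ of radius $O(\log T)$ about $o$,
\[
{\rm vol}(\Gamma_N\backslash\Omega_N)\le2\sum_{\gamma\in\Gamma/\Gamma_N}{\rm vol}(\gamma\Omega_N\cap\mathcal B).
\]
Each term is $T^{O(1)}$, since $\gamma\Omega_N$ is totally geodesic. The Hodge norm of $\gamma v$ is constant on $\gamma\Omega_N$ and equals $\|v\|_{z_0}$. So a nonzero term has $\|\gamma v\|_o\le T^{O(1)}$. There are $T^{O(1)}$ integer tuples of this norm, and each arises from boundedly many cosets.
\end{proof}

\subsection{The size of the monodromy group}
Put $T=d$ in case (a), $T=d+h$ in case (b), and $T=\exp(d^{O(1)})$ in case (c).

\begin{prop}\label{size}
Let $Y$ be as in Theorem \ref{closure}. In cases \textup{(a)} and \textup{(c)}, a $\Gamma$-conjugate of the monodromy group of $Y$ has size $T^{O(1)}$. In case \textup{(b)} the same holds for $Y^\sigma$, for some $\sigma\in{\rm Aut}(\C/k_0)$.
\end{prop}

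\begin{proof}
We first reduce to curves. Choose a finite linear projection of the closure of $Y$ onto $\mathbb P^{\dim Y}$. Choose a reduced hypersurface $H$ containing the branch locus and the images of the singular locus and of the boundary, and a line transverse to $H$. By Zariski's theorem, the fundamental group of the punctured line surjects onto that of the complement of $H$. So the preimage of the line is an irreducible curve with the same monodromy group as $Y$, and this remains true after applying any $\sigma$. The choices need only avoid hypersurfaces of degree $d^{O(1)}$, so they can be made with integer coefficients of size $d^{O(1)}$. By \S\ref{elim} we may therefore assume that $Y$ is a curve.

Since $\m$ is the annihilator of $V^M$ in $\g$, it suffices to span $V^M$ by lattice vectors of norm $T^{O(1)}$ at a point within distance $O(\log T)$ of $\Gamma o$.

\emph{Case} (a). If $X$ is compact, all its points are $O(1)$-moderate, and Theorem \ref{fixed} applies to $Y^{\rm sm}$. Otherwise use Proposition \ref{ball}.

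\emph{Case} (c). Cover $X$ by finitely many simply connected semialgebraic open sets. Their transition maps give a finite subset of $\Gamma$. Form the incidence graph of the $d^{O(1)}$ components of their intersections with $Y^{\rm sm}$, and choose a spanning tree. This shows that the image of $\pi_1(Y^{\rm sm})$ is generated by words of length $d^{O(1)}$ in the transitions. Their common fixed space is cut out by at most $\dim V$ of them, and Cramer's rule applies.

\emph{Case} (b). Fix finitely many forms over $\Qb$, of a common degree $\nu$, which cut out $X^*\setminus X$. Enlarge $k_0$ to contain their coefficients. Let $f$ be one of them which is not identically zero on $Y$. For each coordinate $x_j$ not identically zero on $Y$, put $t_j=f/x_j^\nu$. Let $C$ be $Y^{\rm sm}$ with the zeros of $f$ and of these $x_j$ removed.

Let $\mathcal S$ consist of the finite nonzero values taken by the $t_j$ at their critical points and at the punctures of $C$. It has $d^{O(1)}$ elements, each of height $T^{O(1)}$. The average of $\log^+|1/\sigma(\alpha)|$ over the conjugates of $\alpha$ over $k_0$ is at most $[k_0:\Q]\,h(\alpha)$. So after conjugating $Y$ we have $|\alpha|\ge e^{-T'}$ for all $\alpha\in\mathcal S$, where $T'=T^{O(1)}$. We may take $T'\ge100\nu d$.

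Let $y\in C$, and choose $j$ with $|x_j(y)|$ maximal. Suppose that $|t_j(y)|<e^{-2T'}$. Then $y$ lies in a punctured disc in $C$ which covers $\{0<|t|<e^{-T'}\}$ with degree at most $\nu d$. The circle through $y$ has hyperbolic length at most $2\pi\nu d/T'$, so $y\notin C_0$.

Thus every point of $C_0$ has Fubini--Study distance $\gg e^{-2T'}$ from $X^*\setminus X$. Apply the Schwarz lemma to the punctured polydiscs of a normal crossings compactification dominating $X^*$. It shows that such points are within distance $O(\log T')$ of $q(o)$ in $X$. In particular they are $T^{O(1)}$-moderate, and Theorem \ref{fixed} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
The assertion is unchanged by conjugating $Y$ over $k_0$. So by Proposition \ref{size} we may assume that its monodromy group $M$ has size $T^{O(1)}$. A very general point of $Y$ is Hodge generic in $Y$. By \S\ref{wsp}, the monodromy group of $Z$ is then normal in $M$. Now apply Lemma \ref{volume}.
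\end{proof}

\section{Proof of Theorem 1.1 and Corollary 1.2}

Fix a quasi-projective embedding of $\cP$ over $\Qb$, and write $L_p$ for the leaf through $p\in\cP$. The next lemma is essentially known; compare \cite{Bi,BD}.

\begin{lemma}\label{locus}
Let $\cW\subset\cP$ be a closed subvariety of degree $d$, and let $k\ge1$. Then
\[
\Sigma=\{p\in\cW:\dim_p(\cW\cap L_p)\ge k\}
\]
is closed and algebraic, of degree $d^{O(1)}$. If $\cW$ is defined over $\Qb$ and has height $h$, then the components of $\Sigma$ have height $(d+h)^{O(1)}$.
\end{lemma}

\begin{proof}
Work over one of finitely many affine open subsets of $X$ with \'etale coordinates $x_1,\dots,x_n$. The $\partial/\partial x_i$ lift to commuting algebraic vector fields $\xi_i$ along the leaves. Let $f_j$ be equations for $\cW$, of degree $d^{O(1)}$.

A point $p$ lies in $\Sigma$ if and only if, for every choice of $k-1$ linear forms in $x-x(p)$, the ideal $I\subset\mathcal O_{L_p,p}$ generated by them and the $f_j$ has infinite colength. Gabrielov and Khovanskii \cite{GKh} prove that, on the leaves of a fixed system of polynomial vector fields of this kind, an isolated common zero of $n$ polynomials has multiplicity bounded polynomially in their degree. Apply this to $n$ general linear combinations of the generators of $I$. It shows that a finite colength is at most some $\mu=d^{O(1)}$.

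So $I$ has infinite colength exactly when its image in the space of $\mu$-jets has codimension greater than $\mu$. This is the vanishing of certain minors of a matrix of size $d^{O(1)}$. Its nonzero entries are the $\xi^\alpha f_j(p)/\alpha!$ with $|\alpha|\le\mu$ and the coefficients of the linear forms. Expanding the minors in those coefficients gives equations for $\Sigma$ of degree $d^{O(1)}$ and height $(d+h)^{O(1)}$. Now use \S\ref{elim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We identify subsets of $D$ with their projections to $\Omega$. Enlarging $U$ only strengthens the conclusion, so we take it to be a component of $\widehat W\cap D$. Put $k=\dim U$. Points are weakly special, so we may assume $k\ge1$.

Let $\cW=(\beta,\pi)^{-1}(\widehat W)$. Its intersection with the leaf $\Omega\times\{g\}$ is identified with $g\widehat W\cap D$, where $g$ acts on the factor $\widehat\Omega$. Choose $z\in U$ on no other component of $\widehat W\cap D$. Let $\Sigma_0$ be an irreducible component, containing $(z,1)$, of the variety $\Sigma$ of Lemma \ref{locus}. Let $Y$ be the Zariski closure of $\pi(\Sigma_0)$. It has degree $d^{O(1)}$, and height $(d+h)^{O(1)}$ in case (b).

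Choose very general points $(z_i,g_i)$ of $\Sigma_0$ converging to $(z,1)$. Through $z_i$ passes a component $U_i$ of $g_i\widehat W\cap D$ of dimension at least $k$. The irreducible set $U_i\times\{g_i\}$ lies in $\Sigma$. It therefore lies in $\Sigma_0$, because $(z_i,g_i)$ is on no other component. Hence $q(U_i)\subset Y$.

Put $Z_i=\ws{q(U_i)}$. It lies in $\ws Y$ and contains a very general point of $Y$. By Theorem \ref{closure}, its degree satisfies the required bounds. By \cite[Theorem 1.1]{MPT}, applied on the Shimura variety which covers $Z_i$,
\begin{equation}\label{AS}
\dim Z_i\le\dim g_i\widehat W-\dim U_i\le\dim W-k .
\end{equation}

It remains to pass to the limit. The lifts of $\ws Y$ to $\Omega$ are locally finite. So along a subsequence all the $U_i$ lie in one lift $\Omega_M=M(\R)^+z$. By \S\ref{wsp}, $U_i\subset N_i(\R)^+z_i$ and $Z_i=q(N_i(\R)^+z_i)$, where $N_i$ is a connected normal $\Q$-subgroup of $M$. There are finitely many such subgroups, so we may assume that $N_i=N$ for all $i$.

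The orbits of $N(\R)^+$ are the fibres of a holomorphic projection $\varpi$ of $\Omega_M$ onto a factor. Consider the map $(z',g)\mapsto(\varpi(z'),g)$ on the analytic set
\[
\{(z',g)\in\Omega_M\times G(\C):(g^{-1}z',q(z'))\in\widehat W\}.
\]
Its fibre dimension is at least $k$ at each $(z_i,g_i)$, and hence at $(z,1)$ by semicontinuity. Near $z$ the fibre through $(z,1)$ is contained in $U$, which is irreducible of dimension $k$. Therefore $U\subset N(\R)^+z$.

Take $Z=q(N(\R)^+z)$. It is weakly special and has the same dimension as the $Z_i$, so \eqref{AS} holds for it. The closures of the $Z_i$ have bounded degree, so a subsequence converges as cycles, and the closure of $Z$ is a component of the limit. Thus $Z$ satisfies the same degree bounds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{uniform}]
In the proof just given, $0<\dim Z<\dim X$, so $N$ is not normal in $G$. By Proposition \ref{size} and Lemma \ref{volume}, a $\Gamma$-conjugate of $N$ has size $d^{O(1)}$. So the top exterior power of $\mathfrak n$ contains a vector $w\in\bigwedge^\bullet\g_\Z$ which is not $G$-invariant and has $|Q(w,w)|\le d^{O(1)}$. This vector is a Hodge class along $U$.

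Let $E_d$ be the image in $X$ of the Hodge loci of all non-invariant $w$ satisfying this bound. Each locus is a proper totally geodesic subdomain with special image, and on it $\|w\|^2=|Q(w,w)|$. Hence only $d^{O(1)}$ of them meet a fixed compact fundamental set, and each meets it in bounded volume. This bounds the degree of $E_d$.
\end{proof}

\section{Derivatives and variations of Hodge structure}

Ax--Schanuel with derivatives can be phrased on the bundle $\cP$, whose points record the $2$-jets of the translates of $q$; see \cite[\S9]{MPT} and \cite{BCFN}.

\begin{thm}
Let $\cW\subset\cP$ be an irreducible closed subvariety of degree $d$, and of height $h$ in case \textup{(b)}. Let $U$ be a component of its intersection with a leaf. Then $\pi(U)$ lies in a weakly special subvariety $Z$ which satisfies \textup{(a)--(c)}, and whose monodromy group $N$ has
\[
\dim N\le\dim\cW-\dim U .
\]
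\end{thm}

\begin{proof}
Follow the proof of Theorem \ref{main} with this $\cW$. Only \eqref{AS} changes. Applying \cite[Theorem A]{BCFN} over the Zariski closure of the projection of $U_i$ gives $\dim N_i\le\dim\cW-\dim U_i$ in its place.
\end{proof}

Finally we give the corresponding form of the theorem of Bakker--Tsimerman. Let $S$ be a smooth projective variety carrying a polarized variation of $\Z$-Hodge structure with neat monodromy. Let $\Phi:\widetilde S\to\mathcal D$ be the period map, and $\widehat{\mathcal D}$ the compact dual.

\begin{thm}
There are constants $c,\kappa$ with the following property. Let $W\subset\widehat{\mathcal D}\times S$ be irreducible of degree $d$, and let $U$ be a component of its preimage in $\widetilde S$. Then $U$ projects into a weakly special subvariety $Z\subset S$ of degree at most $c\,d^\kappa$, whose monodromy domain has dimension at most $\dim W-\dim U$.
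\end{thm}

\begin{proof}
Let $G$ be the group of the polarization and $\cP$ the frame bundle, and choose a tensor representation $V$ as in \S\ref{wsp}. The proof of Theorem \ref{main}, with \cite[Theorem 1.1]{BT} giving \eqref{AS}, produces the following: a variety $Y\subset S$ of degree $d^{O(1)}$, a connected normal $\Q$-subgroup $N$ of its monodromy group $M$, and a period point $z$ of $Y$, such that $\Phi(U)\subset N(\R)^+z$ and this orbit has dimension at most $\dim W-\dim U$. Let $Z$ be the image in $S$ of a component of $\Phi^{-1}(N(\R)^+z)$ containing $U$. It is weakly special \cite{KO}.

Since $S$ is compact, Theorem \ref{fixed} applies to a curve in $Y$ chosen as in Proposition \ref{size}. Invariant vectors have constant Hodge norm along $Y$, by the theorem of the fixed part \cite{Sc}. So $M$ has size $d^{O(1)}$ for the norm at $z$. The projection $\m\to\mathfrak n$ is orthogonal for that norm. As in Lemma \ref{volume}, $N$ is therefore the stabilizer of an integer tuple $v$ with $\|v\|_z\le d^{O(1)}$, and this norm is constant on $N(\R)^+z$.

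Counting the translates of $v$ shows that only $d^{O(1)}$ monodromy translates of the orbit meet the image of a fixed compact subanalytic fundamental set in $\widetilde S$. Their preimages in this set belong to a single bounded subanalytic family. So their smooth parts of any given dimension have bounded volume, and $\deg Z\le d^{O(1)}$.
\end{proof}

\end{document}
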